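\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pro}{\mathbb{P}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\eps}{\epsilon}

\title{Rate of convergence of the mean and Gaussian fluctuations for longest common subsequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $L_n$ be the length of the longest common subsequence of two independent i.i.d.\ words of length $n$, and let $\gamma=\lim \E L_n/n$ be the Chv\'atal--Sankoff constant. For every non-degenerate letter distribution on a finite alphabet, including the uniform binary one, we prove that $(L_n-\gamma n)/\sqrt n$ converges in law, with all moments, to a non-degenerate centered Gaussian. In particular $\Var L_n/n$ has a positive limit and $\gamma n-\E L_n=o(\sqrt n)$. The main step is a locality theorem: the effect of changing one letter is realized, with high probability, by changing an optimal alignment within a bounded distance of that letter.
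\end{abstract}

\section{Introduction}

\subsection{Longest common subsequences}
Let $X$ and $Y$ be independent sequences of i.i.d.\ letters with a common law on a finite alphabet. Write $L_n$ for the length of the longest common subsequence of $X_1\cdots X_n$ and $Y_1\cdots Y_n$. Chv\'atal and Sankoff \cite{CS} used super-additivity to show that $\E L_n/n$ increases to a limit $\gamma$ along dyadic $n$, and converges to it along all $n$. The ergodic theorem then gives $L_n/n\to\gamma$ almost surely. This paper identifies the next term.

\subsection{The rate of convergence}
The error has two parts:
\begin{equation}\label{eq:two}
L_n-\gamma n=\underbrace{L_n-\E L_n}_{\text{random}}-\underbrace{(\gamma n-\E L_n)}_{\text{non-random}}\ .
\end{equation}
Auffinger, Damron and Hanson \cite{ADH} compared the two parts for general sub-additive processes with weak dependence, and $L_n$ is one of their examples. If the standard deviation has an exponent $\chi\neq1/2$, their theorem says that the non-random part has exponent at least $\chi$. It does not apply when the variance is linear.

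For the random part, Steele \cite{Steele} proved $\Var L_n\le n$. In the uniform case Chv\'atal and Sankoff conjectured $\Var L_n=o(n^{2/3})$, while Waterman \cite{W} conjectured linear order. Linear lower bounds were obtained for strongly biased letters \cite{LM,HMa} and, under conditions on the limit shape, for words with artificially inserted runs \cite{AHM}. Bukh and Cox \cite{BC} list even the divergence of the variance as open for uniform letters. Assuming $\Var L_n\ge cn$, Houdr\'e and I\c{s}lak \cite{HI} give a central limit theorem for $(L_n-\E L_n)/\sqrt{\Var L_n}$; we do not use it. For the non-random part, Alexander \cite{A} proved the bound $O(\sqrt{n\log n})$. These results leave open whether $\Var L_n/n$ converges, which part of \eqref{eq:two} is the larger, and whether $L_n-\gamma n$ has a limit law.

\subsection{Main goals}
We answer these questions with no unproved assumption.
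\begin{enumerate}
\item The limit law. We show in Theorem~\ref{thm:main} that $(L_n-\gamma n)/\sqrt n$ is asymptotically $N(0,\sigma^2)$ with $\sigma>0$. Both the centering and the scaling are exact.
\item The non-random part is negligible. It is $o(\sqrt n)$, while the random part has order $\sqrt n$. Thus $L_n$ falls in the diffusive case excluded in \cite{ADH}, and the two parts of \eqref{eq:two} have different orders.
\item Optimal alignments respond locally to changes of letters. This is Theorem~\ref{thm:local}. Its proof gives a bound on the number of near-optimal alignments and a coalescence statement for them.
\end{enumerate}
No differentiability or strict concavity of the limit shape is assumed. We sketch the argument, and credit the ideas it borrows, in Section~\ref{sec:sketch}.

\section{Main results}

\subsection{Paths and local gains}
The alphabet $\cA$ has $q\ge2$ letters, with probabilities $p_a>0$. We write $P$ for the product law on words of any length, $|w|$ for the length of $w$, and $L(x,w)$ for the length of the longest common subsequence of $x$ and $w$. The words $X,Y$ are indexed by $\mathbb Z$, and $X_{(i,i']}=X_{i+1}\cdots X_{i'}$. For $z\le z'$ in $\mathbb R^2$, round coordinates down and put $L(z,z')=L(X_{(z_1,z_1']},Y_{(z_2,z_2']})$. Define
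\[
f(z)=\E L(0,z),\qquad g(z)=\lim_N \frac{f(Nz)}{N},\qquad \psi(\lambda)=\lim_n\frac1n\log\E e^{\lambda(L_n-\gamma n)}\quad(\lambda>0).
\]
By super-additivity $f\le g$, and the last limit is a supremum. The function $g$ is concave, homogeneous, symmetric, non-decreasing and $1$-Lipschitz in each variable, and $g(1,1)=\gamma$.

A \emph{path} goes from $(0,0)$ to $(n,n)$ by steps $(1,0)$, $(0,1)$, $(1,1)$. First coordinates are \emph{columns} and second coordinates are \emph{rows}. The \emph{score} of a path is the number of its diagonal steps that end at a point $(i,y)$ with $X_i=Y_y$. The maximal score is $L_n$. The \emph{gap} of a path is $L_n$ minus its score, and a \emph{geodesic} is a path of gap zero. Fix any rule selecting a geodesic $\pi_*$.

List the $2n$ letters as $\xi_1,\dots,\xi_{2n}$, and let $L_n^{i,a}$ be the value of $L_n$ after $\xi_i$ is replaced by $a$. The letter $\xi_i$ is read by exactly one step of $\pi_*$. Let $z,z'$ be the vertices of $\pi_*$ lying $r$ steps before and after this step, or the endpoints of $\pi_*$ if these come first. The \emph{local gain} $\Gamma_i^r(a)$ is the change in $L(z,z')$ when $\xi_i$ is replaced by $a$. It is non-decreasing in $r$ and at most $L_n^{i,a}-L_n$.

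\subsection{Main theorem}

\begin{thm}\label{thm:main}
The limit $\sigma^2=2\lim_{\lambda\downarrow0}\psi(\lambda)/\lambda^2$ exists and is positive, and for every real $t$,
\[
\E\exp\Big(t\,\frac{L_n-\gamma n}{\sqrt n}\Big)\to e^{\sigma^2t^2/2}.
\]
In particular,
\[
\frac{L_n-\gamma n}{\sqrt n}\Rightarrow N(0,\sigma^2),\qquad \frac{\Var L_n}{n}\to\sigma^2,\qquad \gamma n-\E L_n=o(\sqrt n).
\]
\end{thm}

\begin{remark}
The theorem is not a consequence of super-additivity and concentration alone. If one word is random and the other periodic, the limit can be the minimum of two Gaussians, and the mean then has a correction of order exactly $\sqrt n$ \cite{BC}.
\end{remark}

\begin{remark}
Our proof gives no rate in the bound $o(\sqrt n)$. The order $n^{1/3}$ conjectured in \cite{BC} remains open.
\end{remark}

The proof rests on the following two results.

\begin{thm}\label{thm:local}
Let $\eps(r,n)=\frac1{2n}\sum_{i=1}^{2n}\sum_a p_a\,\E[L_n^{i,a}-L_n-\Gamma_i^r(a)]$. Then $\lim_{r}\limsup_n\eps(r,n)=0$.
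\end{thm}

\begin{prop}\label{prop:sqrt}
There is a constant $C$ such that
\begin{enumerate}
\item $g(a,b)-f(a,b)\le C\sqrt{a+b}$ for all integers $a,b\ge0$;
\item $\log\E e^{\lambda(L_n-\gamma n)}\ge n\psi(\lambda)-C\log(2+\lambda^2n)$ for $0<\lambda\le1/2$ and $n\ge1$.
\end{enumerate}
\end{prop}

\section{Sketch of the proof of Theorem~\ref{thm:main}}\label{sec:sketch}

\textbf{Step 1:} (Amplifying a tilt.) By locality, a very weak exponential tilt of the letters can be scaled up with a proportional gain. Hence any subsequential limit $Z$ of $(L_n-\gamma n)/\sqrt n$ is such that $t^{-1}\log\E e^{tZ}-\sigma^2t/2$ is non-increasing. Proposition~\ref{prop:sqrt} then forces this function to vanish. This is a discrete, asymptotic form of the convexity of $t^{-1}\log\E e^{tF}$ for convex functions $F$ of Gaussian vectors, which is proved by scaling a drift (see Chen \cite{Chen} and the references there). Proposition~\ref{prop:sqrt} refines the counting of coarse paths in \cite{A}; compare the multi-scale bounds of \cite{BSS}.

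\medskip\noindent
\textbf{Step 2:} (Cheap gains.) One can raise $L$ by correlating the two words, without changing either marginal, at an arbitrarily small entropy cost per unit gained. The reason is that a correlated block planted at a random place on a geodesic earns back the entropy of its position. A similar use of rare regions appears in Junk's work on polymers \cite{Junk}.

\medskip\noindent
\textbf{Step 3:} (Few paths.) If exponentially many near-optimal paths crossed a column, Step 2 would let one of them profit from resampling a few letters there. But resampling does not change the law of $L_n$.

\medskip\noindent
\textbf{Step 4:} (Locality.) Near-optimal paths that branch must soon be able to rejoin. We prove this by local modification and counting, in the manner of Licea and Newman \cite{LN}. Together with Step 3 and the chain rule for entropy, it gives Theorem~\ref{thm:local}.

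\medskip\noindent
\textbf{Step 5:} (Positivity.) A long run of one letter lowers $L_n$ on average. Runs were used in this way in \cite{AHM}. What is new here is that Step 3 prevents the geodesic from seeking out a favorable piece of $Y$ for the run.

\section{The limit theorem}\label{sec:limit}

Constants $C,c>0$ may change from line to line and may depend on $p$ and on parameters already fixed. We write $H(\nu)$ for the relative entropy of $\nu$ with respect to $P$. Besides basic properties of entropy, we use two standard inequalities \cite{BLM}.
\begin{itemize}
\item (Bounded differences.) If $F$ is a function of $N$ independent letters, each of which changes it by at most $1$, then $\log\E e^{\lambda(F-\E F)}\le\lambda^2N/8$.
\item (Marton.) A law $\nu$ on $\cA^N$ can be coupled with $P$ at mean Hamming distance at most $\sqrt{NH(\nu)/2}$.
\end{itemize}
In this section we assume Theorem~\ref{thm:local} and Proposition~\ref{prop:sqrt}. Put $v=\liminf_{\lambda\downarrow0}\psi(\lambda)/\lambda^2$, which lies in $[0,1/4]$.

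\begin{prop}\label{prop:amp}
Fix $t>0$, and let $Q_{n,t}$ be the law on $2n$ letters with density proportional to $e^{tL_n/\sqrt n}$. Then $\limsup_nH(Q_{n,t})\le vt^2$.
\end{prop}

\begin{proof}
Write $Q=Q_{n,t}$ and $\lambda=t/\sqrt n$. Given all other letters, the $Q$-law of $\xi_i$ is proportional to $p_ae^{\lambda L_n^{i,a}}$. Hence $Q(\xi_i=a\mid\xi_{<i})=p_a(1+\lambda u_i(a))$, where $\sum_ap_au_i(a)=0$ and
\begin{equation}\label{eq:drift}
u_i(a)=\E_Q\Big[L_n^{i,a}-\sum_bp_bL_n^{i,b}\ \Big|\ \xi_{<i}\Big]+O(\lambda).
\end{equation}
In particular $|u_i|\le2$ for large $n$. With $V_n=n^{-1}\sum_i\E_Q\sum_ap_au_i(a)^2$, the chain rule gives $H(Q)=t^2V_n/2+o(1)$.

Fix $r$ and a small $\Lambda>0$. Sample $\xi$ from $Q$ and mark each letter independently with probability $2\Lambda$. Replace each marked $\xi_i$ by a sample from $p_a(1+u_i(a)/2)$, and call the result $\xi'$, with law $Q'$. Given $\xi_{<i}$ and $\xi'_{<i}$, the law of $\xi_i'$ is $p_a(1+(\Lambda+O(\lambda))u_i(a))$. By the chain rule and convexity,
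\[
H(Q')\le n\big(\Lambda^2V_n/2+C\Lambda^3+o(1)\big).
\]
Local gains add for letters read more than $2r+1$ steps apart on $\pi_*$. The expected number of marked letters that are closer than this to another one is at most $C\Lambda^2rn$. So
\[
\E_{Q'}L_n\ge\E_QL_n+\Lambda\sum_i\E_Q\sum_ap_a(2+u_i(a))\Gamma_i^r(a)-C\Lambda^2rn.
\]
The density of $Q$ has second moment at most $C_t$. By Cauchy--Schwarz, replacing $\Gamma_i^r(a)$ by $L_n^{i,a}-L_n$ changes the double sum by at most $C_tn\sqrt{\eps(r,n)}$. After this replacement it equals $n(V_n+O(\lambda))$, by \eqref{eq:drift} and because $\E_Q[\sum_ap_aL_n^{i,a}-L_n]=O(\lambda)$. Also $\E_QL_n\ge\E L_n=\gamma n-o(n)$. The variational inequality $n\psi(\Lambda)\ge\Lambda\E_{Q'}(L_n-\gamma n)-H(Q')$ now yields
\[
\frac{\psi(\Lambda)}{\Lambda^2}\ge\frac12\limsup_nV_n-C_t\limsup_n\sqrt{\eps(r,n)}-C\Lambda r.
\]
Take the lower limit as $\Lambda\downarrow0$, and then let $r\to\infty$.
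\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}, except for $\sigma>0$]
Let $Z_n=(L_n-\gamma n)/\sqrt n$. By Proposition~\ref{prop:sqrt}(1) and bounded differences, $\log\E e^{tZ_n}\le C|t|+t^2/4$. So every subsequence has a further subsequence converging in law to some $Z$, and along it the moment generating functions and their derivatives converge locally uniformly. For $t>0$ put
\[
\Phi(t)=t^{-1}\log\E e^{tZ}-vt.
\]
The derivative of $t^{-1}\log\E e^{tZ_n}$ is $H(Q_{n,t})/t^2$, so $\Phi$ is non-increasing by Proposition~\ref{prop:amp}. Proposition~\ref{prop:sqrt}(2) gives $\Phi(t)\ge-Ct^{-1}\log(2+t^2)$, which tends to $0$ as $t\to\infty$. Hence $\Phi\ge0$. On the other hand $\Phi(0+)=\E Z\le0$. Thus $\Phi\equiv0$, and by analyticity $Z$ is $N(0,2v)$.

Finally, apply Proposition~\ref{prop:sqrt}(2) with $n=\lceil t^2/\lambda^2\rceil$. This gives $\limsup_{\lambda\downarrow0}\psi(\lambda)/\lambda^2\le v+Ct^{-2}\log(2+t^2)$ for every $t$, so the limit defining $\sigma^2$ exists.
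\end{proof}

\section{Near-optimal paths}\label{sec:paths}

We now prove Theorem~\ref{thm:local}. Proposition~\ref{prop:sqrt} is proved independently in Appendix~\ref{app}, and we use its first part freely.

\subsection{Slopes and resampling}
A \emph{supporting pair} at $\theta>0$ is a pair $(\alpha,\beta)$ such that $g(a,b)\le\alpha a+\beta b$ for all $a,b\ge 0$, with equality at $(1,\theta)$. Its \emph{contact interval} is $\{\theta':g(1,\theta')=\alpha+\beta\theta'\}$.

\begin{lem}\label{lem:shape}
For $\theta\in(1/q,q)$ we have $g(1,\theta)<\min(1,\theta)$, and every supporting pair satisfies $0<\alpha,\beta<1$, $\alpha+q\beta>1$ and $q\alpha+\beta>1$. Its contact interval is a compact subset of $(1/q,q)$. The only supporting pair is $(1,0)$ for $\theta\ge q$ and $(0,1)$ for $\theta\le1/q$, and the pairs converge to these as $\theta\uparrow q$ and $\theta\downarrow1/q$.
\end{lem}

\begin{proof}
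Embedding $X$ greedily in $Y$ uses i.i.d.\ numbers of letters, with mean $q$. So $g(1,\theta)=1$ for $\theta\ge q$. For $\theta<q$ and small $\eps$, a given set of $(1-\eps)n$ letters of $X$ embeds in $\theta n$ letters with probability at most $e^{-cn}$, where $c$ does not depend on $\eps$. A union bound gives $g(1,\theta)<1$, and hence $\beta>0$.

We claim that $\alpha+q\beta>1$ for any supporting pair with $\beta>0$. Fix distinct letters $0,1$ and an integer $m>1/\beta$, and embed $X$ greedily in blocks of $m$ letters, with one exception. If the block is $01^{m-1}$ and the next $m-1$ letters of $Y$ are $1^{m-1}$, skip the $0$ and match the rest. This happens with some probability $\eps>0$. It loses one match and saves at least $m$ letters of $Y$. By the law of large numbers $g(1,q-\eps)\ge1-\eps/m$, so $\alpha+q\beta\ge1+\eps(\beta-1/m)$. The remaining statements follow by symmetry, since limits of supporting pairs are supporting pairs.
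\end{proof}

The next bound is of the type used in \cite{HMdiag}.

\begin{lem}\label{lem:blocks}
Let $x_1,\dots,x_N$ and $y$ be independent words of law $P$, with $|x_b|\le K$ and $|y|\le C_0NK$. Let $\mathcal D$ be the maximum of $\sum_b|L(x_b,w_b)-g(|x_b|,|w_b|)|$ over all subwords $w_1\cdots w_N$ of $y$. Then $\E\mathcal D\le CNK^{2/3}$, and $\mathcal D\le CNK^{2/3}$ with probability at least $1-e^{-N}$.
\end{lem}

\begin{proof}
Replacing $g$ by $f$ costs at most $CN\sqrt K$. The sum of absolute values is then a maximum over signs. There are at most $(CK)^N$ choices of cuts and signs, and each gives a centered function of $CNK$ letters with bounded differences.
\end{proof}

For a path $\pi$, let $\pi(i)$ be the row of its first vertex in column $i$. On a \emph{window} $(i,i+K]$ its \emph{partner} is $w=Y_{(\pi(i),\pi(i+K)]}$ and its \emph{slope} is $|w|/K$. Suppose words of lengths $n_1$ and $n_2\le Cn_1$ are given, and the first is cut into $N$ windows $x_b$ of length at most $K$. Let $w_b$ be their partners for a geodesic, the last one extending to the end of the second word. Then for any supporting pair, Lemma~\ref{lem:blocks} gives
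\begin{equation}\label{eq:slopes}
\E\sum_b\big[\alpha|x_b|+\beta|w_b|-g(|x_b|,|w_b|)\big]\le\alpha n_1+\beta n_2-f(n_1,n_2)+CNK^{2/3}.
\end{equation}

From now on $M=L_n$, and the column $i$ is uniform in $\{0,\dots,n-1\}$ and independent of the letters. Let $\bar L_K(w)=\E L(U,w)$, where $U$ is a \emph{fresh} (independent, law $P$) word of length $K$. Let $M(u)$ be the value of $M$ when the window $(i,i+K]$ is replaced by the word $u$. Then
\[
M(u)=\max_{w=Y_{(y,y']}}[V(w)+L(u,w)],\qquad V(w)=L(0,(i,y))+L((i+K,y'),(n,n)).
\]

\begin{lem}\label{lem:stable}
There are a compact interval $J\subset(1/q,q)$ and $c_1>0$ such that for each $\eps>0$, outside an event of probability $C_\eps(K^{-1/3}+K/n)$, the window $(i,i+K]$ is \emph{$\eps$-stable}. This means:
\begin{enumerate}
\item $\E_U(M(U)-M)_+\le\eps K$ for $|U|=K$. In particular $V(w)+\bar L_K(w)\le M+\eps K$ for all $w$.
\item If $|w|/K\notin J$ and $\bar L_{K'}(w)\ge g(K',|w|)-c_1K$ for all $K'\le2K$, then $V(w)+g(K,|w|)\le M-2c_1K$.
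\end{enumerate}
\end{lem}

\begin{proof}
Let $J_0\subset(1/q,q)$ be a compact neighborhood of the contact interval of $(\gamma/2,\gamma/2)$. Choose $c_0>0$ with $2c_0\le\alpha\le1-2c_0$ for all supporting pairs on a neighborhood of $J_0$. Let $d=\lfloor\eps_1K\rfloor$, with $\eps_1$ small, and let $|U|=K'\in\{K-d,K,K+d\}$.

The modified word is i.i.d.\ and independent of $i$ and of the removed word $x$. If $w$ is the partner of $U$ for its geodesic, then $M(U)-M\le L(U,w)-L(x,w)$. Apply Lemma~\ref{lem:blocks} and \eqref{eq:slopes}, averaging over shifts of the windows. The last difference is $g(K',|w|)-g(K,|w|)$ up to a mean error $CK(K^{-1/3}+K/n)$, and $|w|/K'\in J_0$ with probability at least $1-C(K^{-1/3}+K/n)$. Markov's inequality now gives item 1, and also
\[
V(w)+\bar L_{K+d}(w)\le M+(1-2c_0)d+c_1K,\qquad V(w)+\bar L_{K-d}(w)\le M-2c_0d+c_1K
\]
for all $w$, where $c_1=c_0\eps_1/5$. By Lemma~\ref{lem:shape} we can choose $J$ large and $\eps_1$ small so that $g(K+d,j)\ge g(K,j)+(1-c_0)d$ when $j/K$ is above $J$, and $g(K-d,j)\ge g(K,j)-c_0d$ when $j/K$ is below $J$. Item 2 follows.
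\end{proof}

Since $g(K',j)=K'$ for $j\ge2qK$, the hypothesis in item 2 need only be checked for the first $2qK$ letters of $w$. We fix a compact interval $J'\subset(1/q,q)$ whose interior contains the contact intervals of all supporting pairs at points of $J$.

\subsection{Cheap gains}
A \emph{$\theta$-coupling} is a pair $(U,W)$ of words with marginals $P$ and lengths $\ell$ and $\lceil\theta\ell\rceil-1$. Its \emph{gain} is $G=\E L(U,W)-g(\ell,\theta\ell)$, and its \emph{cost} is the mutual information $I=I(U;W)$.

\begin{lem}\label{lem:cheap}
Suppose $\theta\in(1/q,q)$ and $g(1,\cdot)$ is not affine on any neighborhood of $\theta$. Then there are $\theta$-couplings with $G>0$ and $I/G$ arbitrarily small.
\end{lem}

\begin{proof}
Copying one word into the other gives $G>0$ for large $\ell$. Any coupling with $G>0$ has $I>0$, and we show how to lower its ratio $I/G$ by a fixed factor. Let $m\to\infty$ and set
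\[
K=m\ell,\quad j=m|W|,\quad N=\lceil e^{mI/4}\rceil,\quad n=NK,\quad \eps=N^{-1/10}.
\]
Let $Q$ be the law of $m$ concatenated independent copies of $(U,W)$, and put $\imath=\log(Q/(P\otimes P))$. Take independent words $x,y$ of lengths $n$ and $\lceil\theta n\rceil-1$. Cut $x$ into $N$ windows of length $K$, with geodesic partners $w_b$.

For uniform $b$, \eqref{eq:slopes} shows that the mean distance from $|w_b|/K$ to a contact interval containing $\theta$ tends to $0$. Since $\theta$ is an endpoint of this interval and $\E|w_b|/K\to\theta$, we get $|w_b|/K\to\theta$ in probability. Thus $|w_b|\ge j$ with probability tending to $1$. Let $W_b$ consist of the first $j$ letters of $w_b$, or be fresh if $w_b$ is too short. Sample $U_b$ from $Q(\cdot\mid W_b)$, independently for different $b$.

The cuts take at most $(CK)^N$ values. So, conditionally on $x$ and the cuts,
\begin{equation}\label{eq:deficit}
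\E H(\text{law of }(U_b)_b)\le\E H(\text{law of }(W_b)_b)\le CN\log K.
\end{equation}
For uniform $b$, the pair $(U_b,W_b)$ therefore has relative entropy $O(\log K)=o(m)$ with respect to $Q$. Events of $Q$-probability $e^{-cm}$ remain unlikely, so $L(U_b,W_b)/m\ge\E L(U,W)-o(1)$ and $\imath(U_b,W_b)/m\to I$, in probability and in mean.

Let $B$ contain each $b$ independently with probability $\eps$, and form $x'$ from $x$ by writing $U_b$ in window $b$ for $b\in B$. Using the old cuts and $\sqrt n=o(\eps N)$,
\begin{equation}\label{eq:gain}
\E L(x',y)\ge g(n,\theta n)+\eps Nm(G-o(1)).
\end{equation}
Given $B$, convexity bounds the relative entropy of $(x',y)$ by $\sum_{b\in B}\E\,\imath(U_b,W_b)$. Hence
\[
I(x';y)\le H(\text{law of }(x',y))\le\eps Nm(I+o(1))-I(B;x',y).
\]
Let $T_b$ indicate that $\imath(x_b',w)\ge mI/2$ for some subword $w$ of $y$ of length $j$. If $b\notin B$, Markov's inequality shows that this has probability at most $qne^{-mI/2}\le\eps$. If $b\in B$, it has a probability $\tau_b$ whose average over $b$ tends to $1$. As the events $\{b\in B\}$ are independent,
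\[
I(B;x',y)\ge\sum_bI(\mathbf 1_{b\in B};T_b)\ge\eps\sum_b\Big(\tau_b\log\frac1{2\eps}-\log2\Big)\ge\eps NmI\Big(\frac1{40}-o(1)\Big).
\]

It remains to correct the law of $x'$. By the chain rule, restricting to $b\in B$ multiplies the bound \eqref{eq:deficit} by $\eps$. Marton's inequality then couples $x'$ with a word $x''$ of law $P$ at mean distance $C\eps N\sqrt{K\log K}=o(\eps Nm)$. Generate $x''$ from $x'$ independently of $y$. Then $(x'',y)$ is a $\theta$-coupling satisfying \eqref{eq:gain}, and its cost is at most $I(x';y)\le\eps NmI(39/40+o(1))$.
\end{proof}

\begin{prop}\label{prop:cover}
For each $\delta>0$ there are $s\in(0,1)$ and $c>0$ such that the following holds for large $K$ and $j/K\in J'$. If $\cU\subset\cA^K$ and $P(\cU)\ge1/2$, then all $w\in\cA^j$, outside an \emph{exceptional} set of probability at most $e^{-cK}$, satisfy
\[
P\{u\in\cU:L(u,w)\ge g(K,j)+sK\}\ge e^{-\delta sK}.
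\]
\end{prop}

\begin{proof}
We first show that for all small $s$ there is a law $Q$ on $\cA^K\times\cA^j$, with marginals $P$, under which
\begin{equation}\label{eq:Q}
L(u,w)\ge g(K,j)+2sK\quad\text{and}\quad Q(u,w)\le e^{\delta sK/2}P(u)P(w)
\end{equation}
with probability at least $0.9$. By compactness we may assume $j/K$ is close to a fixed $\theta$.

If $\theta$ is as in Lemma~\ref{lem:cheap}, take a $\theta$-coupling with $I\le\delta G/10$. Concatenate $m=\lceil3sK/G\rceil$ copies of it, and complete the words with independent letters. By the Lipschitz property of $g$, the mean of $L$ is at least $g(K,j)+m(G-2\ell|\theta-j/K|)-o(K)$. So \eqref{eq:Q} follows from the law of large numbers and bounded differences. Otherwise $\theta$ is interior to a contact interval, and we use a coupling for an endpoint of that interval. For small $s$ the remaining letters have a length ratio in the same interval, so nothing is lost.

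Suppose the exceptional set $\mathcal W$ has probability more than $e^{-cK}$. Given $\eps>0$, if $c$ is small, the Hamming $\eps K$-neighborhoods of $\cU$ and $\mathcal W$ each have probability at least $0.9$. So the pairs in these neighborhoods that satisfy \eqref{eq:Q} have $P\otimes P$-measure at least $\frac12e^{-\delta sK/2}$. Move each such pair to a nearest pair in $\cU\times\mathcal W$. For small $\eps$ this lowers $L$ by at most $sK$ and the total measure by a factor at most $e^{\delta sK/4}$. That contradicts the definition of $\mathcal W$.
\end{proof}

\subsection{Few paths}
From now on, \emph{with high probability} means with probability tending to $1$ when first $n\to\infty$ and then $k\to\infty$. A window of length $K$, with word $x$, is \emph{ordinary} for a path if its partner $w$ satisfies $|w|/K\in J'$ and $L(x,w)\le g(K,|w|)+K^{3/4}$.

\begin{prop}\label{prop:few}
Fix $D\ge1$ and $\eta>0$. There are integers $R=R(k)\in[e^{\eta k/2},e^{\eta k}]$ with the following property. For each set $\cY$ of at most $e^{\eta k}$ rows, let $\mathcal E(\cY)$ be an event determined by the letters of $Y$ in $\cY$, of probability at least $1-e^{-\sqrt R}$. With high probability there is such a $\cY$ for which $\mathcal E(\cY)$ occurs and every path of gap at most $Dk$ satisfies:
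\begin{enumerate}
\item on $(i,i+R]$, it stays at distance at least $qR$ from the complement of $\cY$;
\item its slope on $(i,i+R]$ is in $J$;
\item for each $K\in[k,k^2]$, at least $99\%$ of the consecutive windows of length $K$ in $(i,i+R]$ are ordinary for it.
\end{enumerate}
\end{prop}

The paths may be arbitrarily far apart, so a union bound over their positions is not available. We locate them one scale at a time.

\begin{proof}
Put $t=Dk$ and $T=\lceil e^{\eta k/40}\rceil$. Take $s$ from Proposition~\ref{prop:cover} with $\delta=\eta/(200D)$, and let $K_1=\lceil2t/s\rceil$. Then $e^{\delta sK_1}\le T/2$ for large $k$. Set
\[
R=\ell_0=K_1T^{30},\qquad A_h=(T^3+h)^2,\qquad \ell_h=A_h\ell_{h-1},
\]
and choose $h_*$ with $A_{h_*}\le n/\ell_{h_*}\le A_{h_*}^3$. \emph{Cells} of level $h\le h_*$ are the column intervals of a grid of mesh $\ell_h$. These grids, and one of mesh $K_1$, are nested and shifted by a common uniform amount. It suffices to prove the conclusion for most cells of level $0$.

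\medskip\noindent\textbf{Sound states.}
A \emph{state} of level $h$ is a cell of that level together with a set $S$ of between $1$ and $T$ multiples of $\ell=\ell_h$. Its \emph{region} is the set of rows within $10q\ell$ of $S$. Its \emph{children} are the states of level $h-1$ whose cell and region are contained in its own. There are at most $E_h=A_h^{3T}$ children. A \emph{cut sequence} is a sequence $y_0\le\dots\le y_B\le y_0+q\ell$ spanning an interval of the region, where $B=\ell/K_1$; its $b$-th word is $Y_{(y_{b-1},y_b]}$. The state is \emph{sound} if the following hold.
\begin{enumerate}
\item[(a)] For all subwords $x$ of the cell and $w$ of the region with $|w|\le2q\ell$, and all $K'\le2\ell$, both $|L(x,w)-g(|x|,|w|)|$ and $|\bar L_{K'}(w)-g(K',|w|)|$ are at most $\ell^{3/4}$.
\item[(b)] For each $K\in[k,k^2]$, the bound on $\mathcal D$ in Lemma~\ref{lem:blocks} holds for the windows of length $K$ in the cell and every interval of $q\ell$ rows in the region.
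\item[(c)] For any $T$ cut sequences with disjoint ranges, at most $B/4$ indices $b$ are \emph{poor}. Here $b$ is poor if some $T/2$ or more of the $b$-th words $w$ have lengths in $K_1J'$, and the union of their sets $\{u\in\cA^{K_1}:L(u,w)\ge g(K_1,|w|)+sK_1\}$ has measure less than $1/2$.
\item[(d)] If $h=0$, the event $\mathcal E$ of the region occurs.
\end{enumerate}
A state is unsound with probability at most $e^{-\ell^{1/3}}$. This is clear for (a), (b) and (d). For (c), fix the cuts, an index $b$ and a subfamily. Reveal its words one by one, applying Proposition~\ref{prop:cover} to the set of $u$ not yet covered. If this set keeps measure at least $1/2$, at most $e^{\delta sK_1}/2\le T/4$ words are non-exceptional. So $b$ is poor with probability at most $4^Te^{-cK_1T/4}$, independently for different $b$. There are at most $(CK_1)^{BT}$ choices of cuts, so (c) fails with probability at most $e^{-c\ell}$.

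\medskip\noindent\textbf{Bad states.}
Recursively, call a state with $|S|=a$ \emph{bad} if one of the following holds:
\begin{itemize}
\item it is unsound;
\item it has a bad child with more than $a$ rows;
\item it has two bad children with $a$ rows, different cells and disjoint regions.
\end{itemize}
Badness depends only on the letters in the cell and the region. So the largest probability $\rho_h(a)$ of being bad satisfies
\[
\rho_h(a)\le e^{-\ell_h^{1/3}}+E_h\max_{a'>a}\rho_{h-1}(a')+(E_h\rho_{h-1}(a))^2.
\]
For large $k$ we have $(E_h/E_{h-1})^{2T+5}\le2$ and $e^{-\ell_h^{1/3}}\le E_h^{-2T-4}$. Induction gives $\rho_h(a)\le E_h^{-2a-3}$. There are at most $E_{h_*}^2$ states of level $h_*$ with rows in $[0,n]$, so with high probability none is bad.

\medskip\noindent\textbf{Tracking paths.}
Call a path of gap at most $t$ \emph{admissible}, and discard all cells that are not $c_1$-stable. In each remaining cell of level $h_*$, choose a family of admissible \emph{tracked} paths whose rows at the left end are $4q\ell_{h_*}$-separated. Take it maximal subject to having at most $T$ members. These rows, rounded down, define the state of the cell. If there are $T$ tracked paths, \emph{stop} the cell. Otherwise pass to its stable subcells. In each, keep the tracked paths and enlarge the family maximally at the smaller separation, again up to $T$ members. Discard the subcell if its state is bad, and continue in the same way.

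Consider a stable cell with a sound state. By (a) and Lemma~\ref{lem:stable}(2), every admissible path starting within $4q\ell$ of a tracked one has slope in $J$ on the cell. The same holds on each stable subcell, since $\ell_h^{3/4}=o(\ell_{h-1})$. If the cell is not stopped, this covers all admissible paths, by maximality. They then stay within $6q\ell$ of $S$, the tracked paths stay $3q\ell$ apart, and the new states are indeed children.

Such a path also satisfies item 3 on the cell. Indeed, for a supporting pair at its slope, (a) and (b) give
\[
\sum_b\big[\alpha|x_b|+\beta|w_b|-g(|x_b|,|w_b|)\big]\le t+\ell^{3/4}+C\ell K^{-1/3}.
\]
A window with slope outside $J'$ contributes at least $cK$ to this sum, and (b) controls the windows with $L>g+K^{3/4}$. So every cell of level $0$ that is reached, and is neither discarded nor stopped, satisfies the proposition.

\medskip\noindent\textbf{Discarded and stopped cells.}
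By Lemma~\ref{lem:stable}, unstable cells cover an expected fraction at most $C\sum_{h\le h_*}(\ell_h^{-1/3}+\ell_h/n)$ of the columns. If a state is not bad, its bad children have no additional tracked paths, and their regions pairwise intersect. Fix one of them. In any other, some tracked path starts within $22q\ell_{h-1}$ of one of at most $T$ fixed rows. Each tracked path climbs at least $\ell_{h-1}/q$ rows in each stable subcell, so this happens in at most $CT^2$ subcells. The total fraction lost this way is at most $\sum_hCT^2/A_h\le C/T$.

In a stopped cell, item 3 and (c) show that at least half of the windows of length $K_1$ are not poor and are ordinary for at least $T/2$ tracked paths. Resampling such a window raises $M$ by at least $sK_1-K_1^{3/4}-t$ with probability at least $1/2$. So the window is not $(s/6)$-stable. The stopped cells are disjoint, and therefore cover an expected fraction $O(K_1^{-1/3})+o(1)$ of the columns.
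\end{proof}

\subsection{Coalescence}
Two paths are \emph{linked} on $[i_1,i_2]$ if their portions between these columns can be replaced by portions with the same endpoints, no smaller scores and a common vertex.

\begin{lem}\label{lem:link}
There are $\eps_k\to0$ such that for all $k$ and $G$ there is $r>G$ with the following property. For large $n$, with probability at least $1-\eps_k$, any two paths of gap at most $k$ with $\pi(i)=\pi'(i)$ are linked on $[i+G,i+r]$.
\end{lem}

\begin{proof}
Fix a small $c_2>0$, depending only on $p$. Then fix a small $\eps\le c_2/2$ with $\min(1,\theta)-g(1,\theta)\ge8\eps$ on $J'$. Let $K=\lceil k/\eps\rceil$ and $m=\lfloor\eps^2K\rfloor$. Given $\cY$, call a row $y$ with $(y-K,y+2K]\subset\cY$ \emph{repetitive} if one of the following holds.
\begin{enumerate}
\item[(i)] $L(x,w)>\bar L_m(w)+\eps m$ for some subword $x$ of $Y_{(y,y+K]}$ of length $m$ and some subword $w$ in $\cY$ disjoint from $x$.
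\item[(ii)] Some subword of $Y_{(y,y+K]}$, of length $\ell\ge\eps K$, has a common subsequence of length more than $(1-c_2)\ell$ with its own extension by $m$ letters on each side, in which no position is paired with itself.
\end{enumerate}
The pairs of positions in (ii) form a forest, so a given pairing matches with probability at most $(\max_ap_a)^{(1-c_2)\ell}$. For small $c_2$ and $\eps$, a union bound gives (ii) probability at most $e^{-cK}$. For small $\eta$, bounded differences gives the same bound for (i), even conditionally on the letters before $y-K$ when $w$ precedes $x$, or on those after $y+2K$ when $w$ follows $x$.

Let $\mathcal E(\cY)$ be the event that at most $R/K^2$ rows are repetitive. If it fails, there are $R/(CK^3)$ repetitive rows that are $3K$-separated and of the same one of these three types. Revealing letters in the appropriate order, and decreasing $\eta$ if needed, we get $\Pro(\mathcal E(\cY)^c)\le e^{-\sqrt R}$.

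Apply Proposition~\ref{prop:few} to paths of gap at most $K$, on $(i-2R,i-R]$ with these events and also on $(i-R,i]$. Assume its conclusions, and that $99\%$ of the windows of length $K$ in the first interval are $\eps$-stable. All this holds with high probability. Let $F$ be the event that, in addition, two paths $\pi,\pi'$ violate the lemma. We may assume that they agree up to column $i$.

\medskip\noindent\textbf{Forcing a common vertex.}
Choose an $\eps$-stable window in $(i-2R,i-R]$ that is ordinary for $\pi$ and whose partner $w$ starts at a non-repetitive row. Overwrite it by the first $K'=\min(K,|w|)$ letters of $w$, followed by a word $u$ of length $K-K'$. Choose $u$ so that $L(u,w')\le\bar L_{|u|}(w')+\eps K$ for all subwords $w'$ in $\cY$; most $u$ have this property. The copied letters form a diagonal segment $\Delta$ of $K'$ matches. Rerouted along $\Delta$, both $\pi$ and $\pi'$ have new score at least $M+6\eps K$, where $M$ is the old maximum.

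Consider any path with new score at least $M+6\eps K$. Its old gap is at most $K$. Cut the copied letters into pieces of length $m$, and call a piece \emph{near} if its partner overlaps the rows from which it was copied. Suppose all near pieces lie within $\eps K+2m$ columns. Let $w'$ be the partner of the whole window. By the failure of (i) and super-additivity, the path scores at most $\bar L_K(w')+4\eps K$ on the window. By stability its total score is then at most $M+5\eps K$, a contradiction.

So the path has two vertices within $m$ rows of $\Delta$ and $\ell\ge\eps K$ columns apart. If it misses $\Delta$ between them, it scores at most $(1-c_2)\ell$ there, by the failure of (ii). A detour along $\Delta$ scores at least $\ell-2m$, which is no worse. Thus we may assume that the path has a vertex $z$ on $\Delta$.

Let $z^+$ be the top of $\Delta$. From $z$ until it enters the quadrant $\{z'\ge z^+\}$, the path scores at most $z_1^+-z_1$. It enters that quadrant by column $i$, since it climbs at least $R/q$ rows on $(i-R,i]$. So it can be rerouted through $z^+$ without loss.

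\medskip\noindent\textbf{Counting.}
We have shown that in the new words, for some integer $\tau\in[0,K]$:
\begin{quote}
$(*)$ any two paths of gap at most $\tau$ are linked on $[i-2R,i]$, but some two are not linked on $[i+G,i+r]$.
\end{quote}
For fixed $\tau$, $(*)$ cannot hold at both $i$ and $i'$ when $i+G+2R\le i'\le i+r$. So it holds for some $\tau$ with probability at most $C(K+1)(G+2R)/r$. Resampling a uniformly chosen window of $(i-2R,i-R]$ preserves the law of the words. On $F$, it produces $(*)$ with probability at least $(\min_ap_a)^K/R$. Hence $\Pro(F)\le C_k(G+2R)/r$, which is small for large $r$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:local}}
By symmetry it suffices to treat the letters of $X$. Since $\sum_ap_a\E[L_n^{i,a}-L_n]=0$, we must show that the mean local gain from resampling a uniformly chosen letter is at least $-o(1)$.

Let $k=2m$. Put $G_1=1$, let $r_j$ be given by Lemma~\ref{lem:link} for $G=G_j$, and put $G_{j+1}=r_j+1$. Write $Z_j=X_{i+G_j}$ for $j\le m$, write $\omega^-$ for $i$ together with all other letters, and let $\Sigma=\pi_*(i)$. Changing $Z_1,\dots,Z_m$ produces geodesics whose gap in the original words is at most $k$. So, by Proposition~\ref{prop:few}, for each $\eta$ it holds with high probability that $\Sigma$ has at most $e^{\eta k}$ possible values given $\omega^-$. It always has at most $q^m$. Therefore
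\begin{equation}\label{eq:info}
\sum_{j\le m}I(Z_j;\Sigma\mid\omega^-,Z_{<j})=I(Z;\Sigma\mid\omega^-)=o(m).
\end{equation}

Fix $j$. Let $\omega,\omega'$ be conditionally independent samples of the words given $(\omega^-,Z_{<j},\Sigma)$. Write $\pi,\pi'$ for their geodesics and $a,a'$ for their values of $Z_j$. Let $\Gamma(\omega;b)$ be the change in $L$ between the vertices of $\pi$ in columns $i$ and $i+r_j$ when $Z_j$ is replaced by $b$.

With probability at least $1-\eps_k$, the paths $\pi,\pi'$ are linked on $[i+G_j,i+r_j]$, where $\omega$ and $\omega'$ agree. After rerouting, they are geodesics of their respective words through a common vertex $z$. Let $\Lambda(b)$ be the value of $L((i,\Sigma),z)$ when $Z_j=b$; this function is the same for both samples. Then
\[
\Gamma(\omega;a')+\Gamma(\omega';a)\ge[\Lambda(a')-\Lambda(a)]+[\Lambda(a)-\Lambda(a')]=0.
\]
By exchangeability, $\E\Gamma(\omega;a')\ge-\eps_k$.

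Given $\omega$, the law of $a'$ is that of $Z_j$ given $(\omega^-,Z_{<j},\Sigma)$. By \eqref{eq:info} and Pinsker's inequality, for some $j$ this law is within $o(1)$ of $p$ in mean total variation. So $\sum_bp_b\E\Gamma(\omega;b)\ge-o(1)$ as $k\to\infty$. Finally, $\pi_*$ takes more than $r$ steps between columns $i$ and $i+r_j$ with probability at most $Cr_m/r$. Otherwise the local gain of radius $r$ at $Z_j$ is at least $\Gamma(\omega;b)$. Let $n$, then $r$, then $k$ tend to infinity. \qed

\section{The limit is non-degenerate}

We first show that near-optimal paths avoid rare rows.

\begin{lem}\label{lem:rare}
Fix $D\ge1$ and $\beta>0$. Let $\mathcal R\subset[0,n]$ be a set of rows determined by $Y$, with $\E|\mathcal R|\le2ne^{-\beta k}$. With high probability, no path of gap at most $Dk$ has $\pi(i)\in\mathcal R$.
\end{lem}

\begin{proof}
Take $s$ from Proposition~\ref{prop:cover} with $\delta=\beta/(10D)$, let $K=\lceil4Dk/s\rceil$, and let $\eta$ be small. For an interval $I\subset\cY$ of $qR$ rows, define
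\[
\cU_I=\{u\in\cA^K:L(u,w)\le\bar L_K(w)+sK/4\text{ for all subwords }w\text{ in }\cY\setminus I\}.
\]
By bounded differences $P(\cU_I)\ge1/2$, and $\cU_I$ is independent of the letters in $I$. Put $B=\lfloor R/K\rfloor$. Let $\mathcal E(\cY)$ say that, for every $I$ and any $B$ consecutive subwords of $I$, at most $B/100$ of them have length in $KJ'$ and are exceptional for $\cU_I$. It fails with probability at most $e^{\eta k}(CK)^Be^{-cKB/100}\le e^{-\sqrt R}$.

Apply Proposition~\ref{prop:few} to paths of gap at most $K$. Let $F$ be the event that its conclusion holds, that $99\%$ of the windows of length $K$ in $(i,i+R]$ are $(s/4)$-stable, and that some $\pi$ of gap at most $Dk$ has $\pi(i)\in\mathcal R$. Take $I=(\pi(i),\pi(i)+qR]$. On $F$, at least half of the windows are stable, ordinary for $\pi$, and have a non-exceptional partner $w$.

Resample a uniformly chosen window. With conditional probability at least $\frac12e^{-\delta sK}\ge\frac12e^{-\beta k/2}$, it is one of these and the new word $u\in\cU_I$ satisfies $L(u,w)\ge g(K,|w|)+sK$. The new maximum then exceeds $M+sK/2$. A new geodesic has old gap at most $K$. If its partner avoided $I$, stability would bound its score by $M+sK/2$. So at column $i$ it is within $2qR$ of $\mathcal R$, and it climbs at least one row on $(i,i+R]$.

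For a given path and row $y$, at most $R$ columns $i$ satisfy $\pi(i)=y<\pi(i+R)$. Resampling preserves the law of the words, so $\frac12e^{-\beta k/2}\Pro(F)\le CR^2e^{-\beta k}$. For $\eta<\beta/5$ this gives $\Pro(F)\to0$.
\end{proof}

\begin{proof}[Proof that $\sigma>0$]
Let $a$ be a least likely letter, so that $p_a\le1/q$. By Lemma~\ref{lem:shape} there is $c_3\in(0,1)$ such that every supporting pair at a point of $J$ satisfies $\alpha\ge c_3$ and $\alpha+q\beta-1\ge c_3$. Equivalently,
\begin{equation}\label{eq:run}
\min(k,j/q)\le\alpha k+\beta j-c_3k\quad\text{for all }j\ge0.
\end{equation}
Let $\eps=c_3/10$ and $K=\lceil k/c_1\rceil$. Call a row $y$ \emph{rare} if some subword $w$ of $Y_{(y,y+2qK]}$ contains more than $|w|/q+\eps k$ copies of $a$, or has $|\bar L_{K'}(w)-g(K',|w|)|>\eps k$ for some $K'\le2K$. This has probability at most $e^{-\beta_0k}$, for some $\beta_0>0$.

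Replace the window $(i,i+K]$ by $a^kx'$, with $x'$ fresh, and call the new maximum $\hat M$. Let $w$ be the partner for a new geodesic, and put $j=|w|$. This geodesic has old gap at most $2K$. With high probability the following three statements hold.
\begin{itemize}
\item The window is $(\eps k/K)$-stable.
\item The partner starts at a row $y$ that is not rare, by Lemma~\ref{lem:rare}.
\item Every subword $w'$ of $Y_{(y,y+2qK]}$ satisfies $L(x',w')\le\bar L_{K-k}(w')+\eps k$. This follows from a union bound over the $e^{\eta k}$ possible rows in Proposition~\ref{prop:few}, which do not depend on $x'$.
\end{itemize}
If $j/K\notin J$, then $L(a^kx',w)\le k+g(K,j)+2\eps k$, and Lemma~\ref{lem:stable}(2) gives $\hat M\le M-k+2\eps k$. If $j/K\in J$, then \eqref{eq:run}, with a supporting pair at $j/K$, gives
\[
L(a^kx',w)\le\max_{j_1}\big[\min(k,j_1/q)+g(K-k,j-j_1)\big]+3\eps k\le g(K,j)-c_3k+3\eps k.
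\]
Since $V(w)+g(K,j)\le M+2\eps k$, in both cases $\hat M\le M-c_3k/2$.

Always $\hat M\le M+K$. So for some fixed $k$ and all large $n$, $\E(\hat M-M)\le-c_3k/4$. The modified word has the law of $X$ conditioned on $X_{(i,i+k]}=a^k$. Hence the number $N$ of occurrences of $a^k$ in $X_{(0,n]}$ satisfies $\operatorname{Cov}(L_n,N)\le-cn$. As $\Var N\le2kn$, Cauchy--Schwarz gives $\Var L_n\ge c'n$. By Section~\ref{sec:limit}, $\sigma^2=\lim\Var L_n/n>0$.
\end{proof}

\appendix
\section{Proof of Proposition~\ref{prop:sqrt}}\label{app}

Write $|z|=z_1+z_2$ and $e_\theta=(1-\theta,\theta)$. Put $F_\lambda(z)=\lambda^{-1}\log\E e^{\lambda L(0,z)}$ and $G_\lambda(z)=\lim_NF_\lambda(Nz)/N$. Then $f\le F_\lambda\le f+\lambda|z|$ and $g\le G_\lambda\le g+\lambda|z|$. Let $A(m)$ be $1$ plus the maximum of $(g-f)(z)/\sqrt{|z|}$ over lattice points with $1\le|z|\le m$. Rounding costs $O(1)$ per box below, and we absorb these errors without comment.

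\begin{lem}\label{lem:chain}
Let $m=\lceil\lambda^{-2}\rceil\ge4$, $n\ge3m$ and $\theta\in(0,1)$. Let $\hat F$ be the concave envelope of $\theta'\mapsto F_\lambda(ne_{\theta'})$ on $[0,1]$. Then
\[
G_\lambda(ne_\theta)\le\hat F(\theta)+C\sqrt m\,\big(A(m)+\log(n/m)\big).
\]
\end{lem}

\begin{proof}
Write $A=A(m)$. Let $w$ be the largest number in $(0,\min(\theta,1-\theta)]$ such that $2g(e_\theta)-g(e_{\theta-w})-g(e_{\theta+w})\le\lambda$. Let $\ell$ be the linear function that agrees with $g$ at $e_{\theta\pm w}$. We first claim that
\begin{equation}\label{eq:funnel}
\E\max_{|\theta'-\theta|\le w}\big[\ell(me_{\theta'})-L(0,me_{\theta'})\big]\le CA\sqrt m.
\end{equation}
Expand $e_{\theta'}=\sum_{j\ge1}2^{-j}e_{\theta\pm w}$ in binary, and use super-additivity along the partial sums. At stage $j$ there are $2^j$ possible boxes, each of size $m2^{-j}$. By bounded differences, the largest shortfall among them has mean at most $C(A+\sqrt j)\sqrt{m2^{-j}}$. Sum these until $2^j\ge\sqrt m$, and bound the rest by $C\sqrt m$. The same estimate holds for translated and reversed boxes.

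Let $n_0=n-2m$. A path from $0$ to $Nn_0e_\theta$ crosses the lines $|z|=bn_0$ at points $z_b$. Each $z_b$ lies within $wm$, in each coordinate, of a point
\[
c_b=bn_0e_\theta+2wmk_b(-1,1),\qquad k_b\in\mathbb Z,\quad k_0=k_N=0.
\]
Fix a sequence $(k_b)$ that can occur, and let $T$ be the maximum of $\sum_bL(z_{b-1},z_b)$ over compatible increasing sequences $(z_b)$. By super-additivity,
\[
L(z_{b-1},z_b)\le L(c_{b-1}-me_\theta,c_b+me_\theta)-L(c_{b-1}-me_\theta,z_{b-1})-L(z_b,c_b+me_\theta).
\]
The first box on the right has dimensions $ne_{\theta_b}$, where $\theta_b=\theta+2wm(k_b-k_{b-1})/n$. These $\theta_b$ average to $\theta$. The other two boxes are of the form in \eqref{eq:funnel}, and their values of $\ell$ sum over $b$ to $2Nm\ell(e_\theta)\ge2Nmg(e_\theta)-Nm\lambda$.

Average over the $O(Nm)$ letters whose index is within $2m$ of the corresponding coordinate of some $c_b$. Since $T$ has bounded differences, this changes $\log\E e^{\lambda T}$ by at most $CN$. After averaging, the maxima in \eqref{eq:funnel} become their means, and the large boxes depend on disjoint sets of letters. By Jensen's inequality,
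\begin{equation}\label{eq:skeleton}
\lambda^{-1}\log\E e^{\lambda T}\le\sum_bF_\lambda(ne_{\theta_b})-2Nmg(e_\theta)+CNA\sqrt m.
\end{equation}

Put $\kappa=\sum_b|k_b-k_{b-1}|$. If $w=\min(\theta,1-\theta)$, then $\sum_b|\theta_b-\theta|\le2Nw$, so $\kappa\le Nn/m$. Otherwise $g(e_\theta)-\ell(e_\theta)=\lambda/2$, and concavity gives
\[
g(e_{\theta+x})-\ell(e_{\theta+x})\le\frac{3\lambda}2-\frac{\lambda|x|}{2w}.
\]
Then \eqref{eq:skeleton} bounds $\E e^{\lambda T}$ by $\exp(\lambda Nn_0g(e_\theta)+CN(A+n/m)-\kappa)$. Since $G_\lambda\ge g$, the sequences with $\kappa\ge C'N(A+n/m)$ contribute negligibly to $\E e^{\lambda L(0,Nn_0e_\theta)}$ when $C'$ is large.

In either case at most $(C(A+n/m))^N$ sequences remain, and for each of them $\sum_bF_\lambda(ne_{\theta_b})\le N\hat F(\theta)$. Let $N\to\infty$, and use $G_\lambda(2me_\theta)\le2mg(e_\theta)+2m\lambda$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:sqrt}]
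For item 1, let $z=N_0e_\theta$ with $N_0$ large and $\theta\in(0,1)$. For large integers $B,B'$, put $n=\lfloor N_0/B\rfloor$, $m=\lfloor n/B'\rfloor$ and $\lambda=m^{-1/2}$. By Lemma~\ref{lem:chain}, the concave envelope $\hat f$ of $\theta'\mapsto f(ne_{\theta'})$ satisfies
\[
\hat f(\theta)\ge g(ne_\theta)-C\sqrt m\,(A(m)+B').
\]
Up to an arbitrarily small error, this envelope is a mixture of two directions. We can reach $Bne_\theta$ using $B-1$ boxes in these directions and one box in an intermediate direction. By concavity of $g$, the last box falls short of the interpolated value of $f$ by at most $CA(n)\sqrt n$. Therefore
\[
\frac{g(z)-f(z)}{\sqrt{N_0}}\le CA(n)\Big(\frac1{\sqrt B}+\sqrt{\frac B{B'}}\Big)+C(B,B').
\]
Choose $B$, and then $B'$, so that the coefficient of $A(n)$ is at most $1/2$. Induction on $N_0$ shows that $A$ is bounded.

For item 2, the case $n<3m$ follows from item 1 and Jensen's inequality. Otherwise use Lemma~\ref{lem:chain} with $\theta=1/2$. Concatenating a box with its mirror image shows $2F_\lambda(z)\le F_\lambda(n,n)$ for $|z|=n$. So $2\hat F(1/2)\le F_\lambda(n,n)+C$, while $2G_\lambda(ne_{1/2})=\gamma n+n\psi(\lambda)/\lambda$. Multiplying by $\lambda$ gives the claim.
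\end{proof}

\end{document}
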